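\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\bar R}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
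\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{The negative Pell equation over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how often a quadratic extension of a given number field contains a unit of relative norm $-1$, among those extensions which contain an element of norm $-1$. This extends Stevenhagen's conjecture, proved over $\Q$ by Koymans and Pagano, to every number field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A real quadratic field may contain an element of norm $-1$ without containing a unit of norm $-1$. Stevenhagen \cite{Ste93} conjectured that such a unit exists in a proportion $0.58057\ldots$ of the fields which contain such an element. Upper and lower bounds for this proportion were obtained by Fouvry and Kl\"uners \cite{FK10} and improved in \cite{CKMP}. The conjecture was then proved by Koymans and Pagano \cite{KP}, building on work of Smith \cite{Smi17}.

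The same question can be asked for the quadratic extensions of any number field $k$. It is trivial if $\sqrt{-1}\in k$, since $\sqrt{-1}$ then has relative norm $-1$, so we assume throughout that $\sqrt{-1}\notin k$. To our knowledge the answer has not been known for any such $k\neq\Q$. Smith's results over general base fields \cite{Smi22} do not apply, as they concern the family of all quadratic extensions, in which the extensions of interest have density zero. In this paper we answer the question for all $k$.

Let $\cF$ be the set of quadratic extensions $K/k$ with $-1\in\Norm_{K/k}K^\times$, and let $\cF(X)$ consist of those whose relative discriminant has norm at most $X$. For some $k$, part of $\cF$ behaves in a way that is not seen over $\Q$.

\begin{definition}\label{def:special}
Let $v$ be a place of $k$. A class $d\in k_v^\times/k_v^{\times2}$ is \emph{special} if either $k_v(\sqrt d)$ and $k_v(\sqrt{-1})$ are both unramified over $k_v$, or $k_v(\sqrt d)$ is ramified and contains $\sqrt{-1}$. An extension $k(\sqrt d)\in\cF$ is \emph{special} if $d$ is special at every place.
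\end{definition}

Here $\mathbb{C}/\mathbb{R}$ counts as ramified. Consider those $d\in k_v^\times/k_v^{\times2}$ for which $-1$ is a norm from $k_v(\sqrt d)$. Weight each by the reciprocal of the norm of the discriminant of $k_v(\sqrt d)/k_v$ (by $1$ if $v\mid\infty$), and let $w_v$ be the weighted proportion of special classes. Put $w(k)=\prod_{v\mid2\infty}w_v$. For $r\geq1$ and $s\geq0$ put
\begin{gather*}
P_r(s)=\frac{2^{-s(r-1)}}{\prod_{j=1}^s(2^j-1)}\prod_{j\geq r}\frac1{1+2^{-j}},\\
\delta_r=\sum_{s\geq0}P_r(s)\frac{2^r-1}{2^{r+s}-1},\qquad
\delta_r^*=\frac{2^r-1}{2^{r+1}-1}\,\delta_{r+1}.
\end{gather*}

\begin{theorem}\label{thm:main}
Suppose that $\sqrt{-1}\notin k$ and that $k$ has $r$ archimedean places. Then
$$\lim_{X\to\infty}\frac{|\{K\in\cF(X):-1\in\Norm_{K/k}\OO_K^\times\}|}{|\cF(X)|}=(1-w(k))\,\delta_r+w(k)\,\delta_r^*.$$
\end{theorem}

In Theorem \ref{thm:local} we also allow finitely many local conditions, and show that $\delta_r^*$ and $\delta_r$ are the proportions among the special and the non-special extensions.

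For the proof we attach to $K$ a matrix over $\Z_2$ which lifts the R\'edei matrix of genus theory and whose kernel detects the norms of units. It is built from Fox derivatives, like the matrices used by Morishita to describe class groups \cite{Mor12}. Following Smith, we vary the ramified primes in cubes on which the R\'edei matrix is constant. On such a cube, the $2$-adic digits of a Schur complement of the matrix are polynomials. The main new observation is that their terms of highest degree are products of classical R\'edei symbols; all the higher invariants of the primes enter in lower degree. We choose cubes on which these terms form a generalised inner product, and a bound of Babai, Nisan and Szegedy \cite{BNS92} then gives equidistribution. Differencing on cubes and repeated use of Cauchy--Schwarz also appear in recent work over function fields \cite{KPS,She26}.

\begin{remark}
We have $\delta_1=1-P_1(0)=0.58057\ldots$, so for $k=\Q$ we recover the theorem of Koymans and Pagano. Our proof is independent of theirs. In particular, it does not use Smith's higher governing fields or the higher R\'edei reciprocity law of \cite{KP}.
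\end{remark}

\begin{example}\hfill
\begin{enumerate}
\item One has $w_v>0$ exactly when $-1$ is a sum of two squares in $k_v$. So if $-1$ is not a sum of two squares in $k$, for instance if $k$ has a real place, then the limit is $\delta_r$. It equals $0.7748\ldots$ for every real quadratic field and every complex cubic field, and $0.8819\ldots$ for every totally real cubic field.
\item For $k=\Q(\sqrt{-3})$ we have $w(k)=1/35$, and the limit is $0.5713\ldots$.
\item For $k=\Q(\sqrt{-5})$ we have $w(k)=8/11$, and the limit is $0.3461\ldots$.
\end{enumerate}
\end{example}

\section{Units and R\'edei matrices}

In this section we reduce the existence of a unit of norm $-1$ to linear algebra over $\Z_2$ (Proposition \ref{prop:kernel}).

We write $k^\times/k^{\times2}$ and $V_v=k_v^\times/k_v^{\times2}$ additively, and identify their elements with $\F_2$-valued Galois characters. The class of $-1$ is $\eps$, and $(a,b)_v\in\F_2$ is the Hilbert symbol. A class is \emph{trivial at $v$} if its image in $V_v$ is zero.

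Fix a finite set $S$ of places which contains all $v\mid2\infty$ and is such that $\OO_S$ has class number one. For each finite $S'\supset S$, class field theory shows that $\OO_{S'}^\times/\OO_{S'}^{\times2}$, which has dimension $|S'|$, embeds in $V_{S'}=\bigoplus_{v\in S'}V_v$ as its own orthogonal complement. Fix a linear complement to the image of $\OO_S^\times$ in $V_S$. For each prime $p\notin S$, choose a generator $\pi_p$ of $p\OO_S$ whose image lies in this complement.

For a class $a$ we write $\ord_p(a)\in\F_2$ for its valuation modulo $2$, and $\supp a$ for the set of $p\notin S$ with $\ord_p(a)=1$. Let $\cP$ be the set of primes outside $S$ which split in $k(\sqrt{-1})$. By the Hasse norm theorem, $K=k(\sqrt d)$ lies in $\cF$ if and only if $(\eps,d)_v=0$ for all $v$. In that case all real places split in $K$ and $\supp d\subset\cP$. We often identify $K$ with $d$.

\subsection{Selmer groups}
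Let $d\in\cF$. Let $D$ consist of $\supp d$ and the finite places in $S$, and let $H$ be the space of classes with support in $\supp d$. Then $\dim H=|D|+r$. For $v\in D$, let $\varpi_v\in V_v$ be $d$ if $v$ ramifies in $K$, and the non-zero unramified class otherwise. The \emph{R\'edei matrix} is
$$\bR:H\to\F_2^D,\qquad b\mapsto\big((b,\varpi_v)_v\big)_{v\in D}.$$
Let $A$ be the space of $a\in H$ which are trivial at the archimedean places and lie in $\langle\varpi_v\rangle$ for all finite $v\in S$. Put
$$\Sel=\ker\bR,\qquad\Sel^*=A\cap\Sel.$$
Since $(\varpi_v,\varpi_v)_v=(\eps,\varpi_v)_v=0$, we have $d\in\Sel^*$ and $\eps\in\Sel$. Note that $K$ is special if and only if $\eps\in A$.

For $a\in A$ define $\lambda_a\in\F_2^D$ by $a=\lambda_{a,v}\varpi_v$ in $V_v$ for $v\in S$, and by $\lambda_{a,p}=\ord_p(a)$ for $p\in\supp d$. We write $e_v$ for the standard basis of $\F_2^D$.

\begin{lemma}\label{lem:selmer}\hfill
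\begin{enumerate}
\item For $a\in A$ and $b\in H$ we have $\lambda_a\cdot\bR b=\sum_{p\in\supp d}\ord_p(b)(\bR a)_p$.
\item The map $\lambda$ is injective and sends $\Sel^*$ onto the left kernel of $\bR$. In particular $\dim\Sel=\dim\Sel^*+r$.
\item If $p,q\in\supp d$ and $\ord_p=\ord_q$ on $\Sel$, then $\bR g=e_p+e_q$ for some $g\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in\supp d$ the Hilbert symbol on $V_p$ is alternating, so
$$(a,b)_p=\ord_p(a)(b,d)_p+\ord_p(b)(a,d)_p.$$
Thus (1) is Hilbert reciprocity. If $\lambda_a=0$, then $a$ is the class of an $S$-unit which is trivial on $S$, so $a=0$. By (1), $\lambda(\Sel^*)$ lies in the left kernel. Conversely, if $\mu$ lies in the left kernel, then $(\mu_v\varpi_v)_v$ is orthogonal to $H$. It therefore comes from an element of $H$, which lies in $\Sel^*$. For (3), let $n_p\in V_p$ and $n_q\in V_q$ be the non-zero unramified classes. Then $n_p+n_q$ is orthogonal to $\Sel$, so it lies in $H+\bigoplus_{v\in D}\langle\varpi_v\rangle$. Its component in $H$ is the required $g$.
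\end{proof}

\subsection{A $2$-adic lift of the R\'edei matrix}\label{sec:lift}
Let $T$ consist of $S$ and the primes of norm at most $X$. Let $G_T$ be the Galois group of the maximal extension of $k$ unramified outside $T$, and $G$ its maximal pro-$2$ quotient. A basis of $\OO_S^\times/\OO_S^{\times2}$, together with the $\pi_p$ for $p\in T\smallsetminus S$, is a basis of $\Hom(G,\F_2)$. Choose generators $\gamma_1,\dots,\gamma_{|S|}$ and $\sigma_p$ of $G$ dual to this basis, with $\sigma_p$ a generator of an inertia group at $p$. Let $F$ be the free pro-$2$ group on these generators.

For $v\in T$, let $G_v$ be the maximal pro-$2$ quotient of the absolute Galois group of $k_v$. Choose a minimal presentation $F_v\to G_v$ and a lift $F_v\to F$ of $G_v\to G$. For $p\notin S$ we take $F_p$ to be free on $\sigma_p$ and a Frobenius lift $y_p$, the relation being $y_p\sigma_py_p^{-1}=\sigma_p^{\Norm p}$, and we send $\sigma_p$ to $\sigma_p$. These choices are made once for all of $\cF(X)$.

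The group $\HH^2(G,\F_2)$ injects into $\HH^2(G_T,\F_2)$, which injects into the Brauer group of $k$ because $\OO_T$ has class number one \cite[\S8.3]{NSW08}. Hence $\HH^2(G,\F_2)\to\prod_{v\in T}\HH^2(G_v,\F_2)$ is injective. It follows that \emph{the kernel of $F\to G$ is normally generated by the images of the local relations} \cite[Ch.~6]{Koc02}.

Let $d\in\cF(X)$, let $\chi:G\to\{\pm1\}$ be its character, and let $\psi$ be the product of $\chi$ and the $2$-adic cyclotomic character. A continuous cocycle $F\to\Z_2(\psi)$ may be prescribed freely on the generators. Let $Z$ be the module of such cocycles which vanish on $\sigma_p$ for all $p\notin\supp d$. It is free, and $Z/2Z=H$.

Kummer theory and the sequence $0\to\Z_2(1)\to\mathrm{Ind}_K^k\Z_2(1)\to\Z_2(\psi)\to0$ give
\begin{equation}\label{eq:kummer}
\HH^1(G,\Z_2(\psi))=(\OO_{K,T}^\times/\OO_T^\times)\otimes\Z_2 .
\end{equation}
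Indeed, $\HH^2(G_T,\Z_2(1))$ is the Tate module of a Brauer group, hence torsion-free, so restriction to $K$ is injective on it. In the same way, $\HH^1(G_v,\Z_2(\psi))$ is the $2$-adic completion of $(K\otimes k_v)^\times/k_v^\times$ for finite $v$. In both cases reduction modulo $2$ is induced by the norm.

For $v\in D$, let $Z_v$ be the module of cocycles $F_v\to\Z_2(\psi)$ which factor through $G_v$ and, if $v$ splits in $K$, whose class has the same valuation at the two places above $v$. It is saturated in the module of all cocycles on $F_v$. By the previous paragraph its reduction is the hyperplane $\varpi_v^\perp\subset V_v$. So $Z_v$ is the kernel of a $\Z_2$-linear form $\rho_v$ which lifts $(\,\cdot\,,\varpi_v)_v$. For $v\in S$ we choose $\rho_v$ to depend only on the image of $d$ in $V_v$. For $p\in\supp d$, the tame relation shows that we may take
\begin{equation}\label{eq:rho}
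\rho_p(f)=f(y_p)+\frac{\psi(y_p)-1}{2}f(\sigma_p).
\end{equation}
We obtain a lift $R=(\rho_v)_{v\in D}:Z\to\Z_2^D$ of $\bR$.

\begin{proposition}\label{prop:kernel}
The kernel of $R$ has rank $r+1$ and contains $t=(\psi-1)/2$, which reduces to $d+\eps$. Let $U\subset\Sel$ be the reduction of $\ker R$. Then $K$ has a unit of norm $-1$ if and only if $\eps\in U$.
\end{proposition}

\begin{proof}
Every $f\in Z$ vanishes on the local relations at the finite places outside $D$. It also does so at the real places, where $\psi$ is $-1$ on complex conjugation. Thus $\ker R$ consists of cocycles on $G$. By \eqref{eq:kummer}, it consists of those whose class lies in $(\mathcal{J}/\OO_T^\times)\otimes\Z_2$, where $\mathcal{J}$ is the group of $z\in\OO_{K,T}^\times$ which generate a Galois-invariant fractional ideal of $\OO_K$.

For $z\in\mathcal{J}$ the element $z^2/\Norm_{K/k}z$ is a unit. So $\mathcal{J}/\OO_T^\times$ has the same rank as $\OO_K^\times/\OO_k^\times$, namely $r$. The coboundaries have rank one and are generated by $2t$. This gives the first assertion, and shows that $U$ is the image of $\Norm_{K/k}\mathcal{J}$. All units lie in $\mathcal{J}$. Conversely, if $z\in\mathcal{J}$ has norm $-c^2$ with $c\in k^\times$, then $z/c$ generates an invariant ideal of trivial norm, and so is a unit of norm $-1$.
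\end{proof}

\begin{lemma}\label{lem:left}
If $f\in Z$ reduces to an element of $\Sel$, then $\lambda_d\cdot(Rf/2)\equiv0\bmod2$.
\end{lemma}

\begin{proof}
For $v\in D$ we can write $f\equiv f_v+2\eta_v\bmod4$ on $F_v$, with $f_v\in Z_v$ and $\eta_v\in V_v$. Hence $f\bmod4$ factors through $G$, and the quantity in question is $\sum_{v\in D}(\eta_v,d)_v$. Consider the cup product of $f\bmod 4$ with the cocycle $(\chi-1)/2$, which lies in $\HH^2(G_T,\mu_4)$. The class of $(\chi-1)/2$ with coefficients in $\Z_2(\chi)$ is torsion, so it pairs to zero with $f_v$ in $\HH^2(k_v,\Z_2(1))=\Z_2$. The local invariant at $v\in D$ is therefore $\frac12(\eta_v,d)_v$. The other local invariants vanish, and the sum of all of them is zero.
\end{proof}

\section{R\'edei symbols}

We now determine how $R\bmod4$ changes when some of the ramified primes are replaced by others.

\subsection{Reciprocity}
For $\alpha,\beta\in\Hom(G,\F_2)$, let $\phi_{\alpha,\beta}:F\to\F_2$ be the function which vanishes on the generators and satisfies
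$$\phi_{\alpha,\beta}(gh)=\phi_{\alpha,\beta}(g)+\phi_{\alpha,\beta}(h)+\alpha(g)\beta(h).$$
It is the corner entry of a homomorphism from $F$ to the unitriangular $3\times3$ matrices, and it is bilinear in $(\alpha,\beta)$. We have
\begin{equation}\label{eq:conj}
\phi_{\alpha,\beta}(hgh^{-1})=\phi_{\alpha,\beta}(g)+\alpha(h)\beta(g)+\beta(h)\alpha(g).
\end{equation}

Let $\gamma$ be a third character, and let $\Omega$ be the union of $S$ and the three supports. Suppose that at each place of $\Omega$ one of $\alpha,\beta$ is trivial. Then $\phi_{\alpha,\beta}$ is a character on $F_v$ for all $v\in\Omega$, and the homomorphism above kills $\sigma_p$ for $p\notin\Omega$. So it kills all local relations, factors through $G$, and is unramified outside $\Omega$. The \emph{R\'edei symbol} is
$$[\alpha,\beta,\gamma]=\sum_{v\in\Omega}(\phi_{\alpha,\beta},\gamma)_v .$$
The term at a prime $p\notin S$ is $\ord_p(\gamma)\phi_{\alpha,\beta}(y_p)$. The first two parts of the next lemma are a form of R\'edei's reciprocity law (cf.\ \cite{Ste22}).

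\begin{lemma}\label{lem:redei}\hfill
\begin{enumerate}
\item We have $[\alpha,\beta,\gamma]=[\beta,\alpha,\gamma]$.
\item Suppose that $\alpha\neq0$, and that $\beta$ and $\gamma$ are both trivial at each place of $\Omega$ where $\alpha$ is not. Then $[\alpha,\beta,\gamma]=[\alpha,\gamma,\beta]$.
\item Suppose moreover that $\beta=\gamma\neq0$, and let $\hat\alpha\in k^\times$ represent $\alpha$. Then $[\alpha,\beta,\beta]=\sum_v(\sqrt{\hat\alpha},\beta)_v$. Here $v$ runs over the places where $\alpha$ is trivial, and a fixed square root $\sqrt{\hat\alpha}$ is viewed in $k_v$ through the chosen decomposition group.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $g\mapsto\phi_{\alpha,\beta}(g)+\phi_{\beta,\alpha}(g)+\alpha(g)\beta(g)$ is a character which is unramified outside $S$. Its last term vanishes on $F_v$ for $v\in\Omega$. Now apply Hilbert reciprocity.

(2) The functions $\phi=\phi_{\alpha,\beta}$ and $\phi'=\phi_{\alpha,\gamma}$ restrict to quadratic characters over $k'=k(\sqrt\alpha)$, and we apply Hilbert reciprocity over $k'$. Places outside $\Omega$ contribute zero. So does a non-split $v\in\Omega$, since there both characters come from $k_v$. By \eqref{eq:conj}, a split $v\in\Omega$ contributes
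$$(\phi,\phi')_v+(\phi+\beta,\phi'+\gamma)_v=(\phi,\gamma)_v+(\phi',\beta)_v+(\beta,\gamma)_v .$$
The right-hand side vanishes at non-split $v\in\Omega$, and $\sum_{v\in\Omega}(\beta,\gamma)_v=0$.

(3) Let $\theta\in k'^\times$ represent $\phi$, and let $\bar\theta$ be its conjugate. The corestriction of $\phi$ is $\beta$, by \eqref{eq:conj} and the identity $\phi(g^2)=\alpha(g)\beta(g)$. So $\theta\bar\theta$ represents $\beta$, and $\theta-\bar\theta=c\sqrt{\hat\alpha}$ with $c\in k^\times$. At a split place, the Steinberg relation for $\theta/(\theta-\bar\theta)$ gives
$$(\theta,\beta)_v=(c,\beta)_v+(\sqrt{\hat\alpha},\beta)_v .$$
The left-hand sides sum to $[\alpha,\beta,\beta]$. It is therefore enough to show that $(c,\beta)_v=0$ for all non-split $v$. For $v\in\Omega$ this holds by hypothesis. For $v\notin\Omega$ we may multiply $\theta$ by a square in $k_v$ to make it a unit. Then either $c$ has even valuation, or $\theta\equiv\bar\theta\bmod v$ and $\theta\bar\theta$ is a square in $k_v$. In both cases $(c,\beta)_v=0$.
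\end{proof}

\subsection{Cubes}

\begin{definition}
A \emph{cube} consists of $d\in\cF(X)$, distinct primes $x_j\in\supp d$, and distinct primes $x_j'\in(T\cap\cP)\smallsetminus\supp d$, where $j$ runs over a finite set $J$. We require that the class $\alpha_j$ of $\pi_{x_j}\pi_{x_j'}$ is trivial at all places of $S\cup\supp d\cup\{x_i':i\in J\}$ other than $x_j$ and $x_j'$. We also require that the \emph{vertices} $d_z=d+\sum_jz_j\alpha_j$, for $z\in\{0,1\}^J$, lie in $\cF(X)$.
\end{definition}

The \emph{symbols} of a cube are the following elements of $\F_2$, where $i,j,l\in J$ are distinct:
\begin{itemize}
\item the R\'edei symbols $[\alpha_i,\alpha_j,\alpha_l]$ and $[\eps,\alpha_i,\alpha_j]$, which are symmetric by Lemma \ref{lem:redei};
\item the number $\kappa_{ij}$ of $p\in\{x_j,x_j'\}$ such that $\pi_{x_i}\pi_{x_i'}$ is not a fourth power modulo $p$;
\item if $d$ is special, $\tau_j=[\alpha_j,\eps,\eps]$.
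\end{itemize}
They do not change if some $x_j$ is interchanged with $x_j'$.

We identify the objects $D$, $H$, $Z$ at the different vertices by matching $x_j$ with $x_j'$. Thus $b\in H$ corresponds at $d_z$ to $b_z=b+\sum_jz_jb_j\alpha_j$, where $b_j=\ord_{x_j}(b)$. The space $A$ and the vector $t$ do not depend on $z$. Neither does $\bR$. Indeed $(\bR b)_j=(b+b_jd)(y_{x_j})$, and by Hilbert reciprocity against $\alpha_j$, a class with $j$-th coordinate zero takes the same value at $y_{x_j}$ and $y_{x_j'}$. Note also that if $b_j=(\bR b)_j=0$, then $b$ is trivial at $x_j$ and $x_j'$.

Write the matrix $R$ at $d_z$ as
$$R(z)=R(0)+\sum_{\emptyset\neq I\subset J}R_Iz^I,\qquad z^I=\prod_{i\in I}z_i .$$
Each $R_I$ is divisible by $2$. Put $E_I=R_I/2\bmod2$, and put $E_I(a,b)=\lambda_a\cdot E_Ib$ for $a\in A$ and $b\in H$.

\begin{lemma}\label{lem:divisible}
An entry of $R_I$ is divisible by $2^{|I|-e}$, where $e\leq 2$ is the number of its two indices which belong to $J$. In particular $E_I=0$ for $|I|\geq4$.
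\end{lemma}

\begin{proof}
Consider the cocycle which is $1$ on a generator $g$ and $0$ on the others. Its value at $w\in F$ is $\psi(\partial w/\partial g)$, where $\partial w/\partial g$ is the Fox derivative. This is a power series in the quantities $\psi(g')-1$, for $g'$ a generator, with coefficients in $\Z_2$ which depend only on $w$ and $g$. On the cube these quantities are constant, except that $\sigma_{x_i}$ and $\sigma_{x_i'}$ give $2z_i-2$ and $-2z_i$.

Now fix the coordinates $z_j$ which belong to the row and the column of the entry. Then the form $\rho_v$ for this row is a fixed linear combination of values at fixed elements of $F$. So the entry is a power series in the remaining $2z_i$.
\end{proof}

\begin{proposition}\label{prop:cube}
Let $i,j,l\in J$ be distinct.
\begin{enumerate}
\item For $b\in H$ we have
$$E_{ijl}b=[\alpha_i,\alpha_j,\alpha_l]\big((b_j+b_l)e_i+(b_i+b_l)e_j+(b_i+b_j)e_l\big).$$
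\item We have $E_{ij}\eps=[\eps,\alpha_i,\alpha_j](e_i+e_j)$. If $d$ is special, then also $E_{ij}(\eps,b)=[\eps,\alpha_i,\alpha_j](b_i+b_j)$ for all $b\in H$.
\item Let $a\in\Sel^*$, and let $g\in A$ satisfy $(\bR g)_i=(\bR g)_j=0$. If $a_ia_j=0$ or $g\in\Sel^*$, then
$$E_{ij}(g,a)+E_{ij}(a,g)=[\eps,\alpha_i,\alpha_j](a_ig_j+a_jg_i).$$
\item If $a\in\Sel^*$ has $a_i=0$ and $a_j=1$, then $E_{ij}(a,a)=\kappa_{ij}$.
\item If $d$ is special, then $E_j(\eps,\eps)=\tau_j$. Moreover $E_j(g,\eps)+E_j(\eps,g)=g_j\tau_j$ for all $g\in A$ with $(\bR g)_j=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f\in Z$ lift $b$, and let $f_z$ be the corresponding cocycle at $d_z$. Let $\ell_z:F\to\Z_2$ be the homomorphism which agrees with $f_z$ on the generators. Then
$$f_z\equiv\ell_z+2\phi_{d_z+\eps,\,b_z}\bmod4 .$$
For $|I|\geq2$, and for $I=\{i\}$ with $b_i=0$, the coefficient of $z^I$ is $2\eta_I$, where
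\begin{equation}\label{eq:eta}
\eta_i=\phi_{\alpha_i,b},\qquad\eta_{ij}=b_j\phi_{\alpha_i,\alpha_j}+b_i\phi_{\alpha_j,\alpha_i},\qquad\eta_I=0\ \text{ for }|I|\geq3 .
\end{equation}
In a row $v\notin I$, the entry of $E_Ib$ is $(\eta_I,\varpi_v)_v$. This row contributes $(\eta_I,a)_v$ to $E_I(a,b)$. In a row $j\in I$ with $|I|\geq2$, formula \eqref{eq:rho} shows that the entry is
$$\eta_{I\smallsetminus j}(y_{x_j})+\eta_{I\smallsetminus j}(y_{x_j'})$$
whenever $\eta_{I\smallsetminus j}$ is defined, where $b$ is replaced by $b+b_j\alpha_j$ in the second term.

Together with Lemma \ref{lem:redei}, this gives (1). It also gives
\begin{align}
E_{ij}b&=[\alpha_i,\alpha_j,b](e_i+e_j)&&\text{if }b_i=b_j=(\bR b)_i=(\bR b)_j=0,\label{eq:right}\\
E_{ij}(a,b)&=[\alpha_i,\alpha_j,a](b_i+b_j)&&\text{if }a_i=a_j=(\bR a)_i=(\bR a)_j=0,\label{eq:left}
\end{align}
and these contain (2). From $R(z)t=0$ and Lemma \ref{lem:left}, we get
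\begin{equation}\label{eq:trivial}
E_Id=E_I\eps,\qquad E_I(d,b)=0\ \text{ for }b\in\Sel .
\end{equation}

(3) Consider the alternating form $B(g,g')=E_{ij}(g,g')+E_{ij}(g',g)$ on the space of $g\in A$ with $(\bR g)_i=(\bR g)_j=0$. By \eqref{eq:right} and \eqref{eq:left}, it depends only on the $i$-th and $j$-th coordinates. This settles the case $a_i=a_j=0$. By \eqref{eq:trivial} and (2),
$$B(d,a')=[\eps,\alpha_i,\alpha_j](a_i'+a_j')\quad\text{for }a'\in\Sel^* .$$
If $a_i\neq a_j$, this formula with $a'=a$ determines $B$ and gives the claim. If $a_i=a_j=1$, then $B(g,a)=B(g,d)$ and we take $a'=g$.

(4) Row $j$ contributes $\phi_{\alpha_i,a}(y_{x_j})+\phi_{\alpha_i,a+\alpha_j}(y_{x_j'})$, and row $i$ contributes nothing. Every other row $v$ contributes $(\phi_{\alpha_i,\alpha_j},a)_v$. Hence
$$E_{ij}(a,a)=[\alpha_i,a,a]+[\alpha_i,a+\alpha_j,a+\alpha_j].$$
Apply Lemma \ref{lem:redei}(3) to both symbols, with $\hat\alpha=\pi_{x_i}\pi_{x_i'}$. All terms vanish or cancel except those at $x_j$ and $x_j'$, whose sum is $\kappa_{ij}$.

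(5) If $g_j=0$, then $E_j(g,\eps)=[\alpha_j,\eps,g]$ and $E_j(\eps,g)=[\alpha_j,g,\eps]$ by \eqref{eq:eta}. These agree by Lemma \ref{lem:redei}, and for $g=\eps$ they equal $\tau_j$. By linearity it remains to treat $g=d$, where the claim follows from \eqref{eq:trivial}.
\end{proof}

\section{Distribution of the ramified primes}

As in \cite{Smi17,Smi22}, we partition almost all of $\cF(X)$ into products of sets of primes. We then find the distribution of $\Sel^*$ (Proposition \ref{prop:rank}), and show that the symbols of a cube can be prescribed at will (Proposition \ref{prop:cover}).

Fix $\nu\in V_S$ with $(\eps,\nu)_v=0$ for all $v\in S$. Let $\cF_\nu(X)$ be the set of $d\in\cF(X)$ with image $\nu$ in $V_S$. Either all of its members are special or none are, and accordingly we call $\nu$ special or not. Let $\Delta_\nu$ be the norm of the part of their discriminant supported in $S$. The following is a special case of the count of extensions with prescribed norms by Frei, Loughran and Newton \cite{FLN22}.

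\begin{lemma}\label{lem:count}
We have $|\cF_\nu(X)|\sim c\,\Delta_\nu^{-1}X(\log X)^{-1/2}$, where $c>0$ does not depend on $\nu$.
\end{lemma}

\begin{proof}
A member $d$ is determined by its support. A finite subset of $\cP$ occurs as a support if and only if $\sum_pu(\Frob_p)=\sum_{v\in S}(u,\nu)_v$ for all $u\in\OO_S^\times/\OO_S^{\times2}$, where $p$ runs over the subset. Detect these conditions by orthogonality. The Euler product $\prod_{p\in\cP}(1+(-1)^{u(\Frob_p)}\Norm p^{-s})$ has a singularity of order $1/2$ at $s=1$ if $u\in\langle\eps\rangle$, and of order $0$ otherwise. The Selberg--Delange method \cite[Ch.~II.5]{Ten15} gives the result.
\end{proof}

\subsection{Boxes}
Put $\cL=\log\log X$ and $y=\exp\exp\sqrt{\cL}$. Call a prime outside $S$ \emph{small} if its norm is at most $y$, and \emph{large} otherwise. Cut $(y,\infty)$ into intervals whose endpoints have ratio $1+1/\log X$.

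Let $\fs$ be a set of small primes in $\cP$. A \emph{cell} for $\fs$ is the set of primes in $\cP$ with norm in a given interval and with a given Frobenius element in $k(\sqrt b:\supp b\subset\fs)$. By Hilbert reciprocity and the choice of $\pi_p$, the image of $\pi_p$ in $V_{S\cup\fs}$ is constant on each cell.

A \emph{box} is given by $\fs$, an $S$-unit class $u$, and cells $X_1,\dots,X_N$ lying in distinct intervals, with upper endpoints $Q_1<\dots<Q_N$. Its members are the classes of
$$u\prod_{p\in\fs}\pi_p\prod_{j\leq N}\pi_{x_j},\qquad x\in X_1\times\dots\times X_N .$$
They have the same image in $V_S$, and we only consider boxes for which this image is $\nu$. Call an index $j$ \emph{low} if $Q_j\leq\exp\exp(\cL^{3/5})$. A box is \emph{good} if it is contained in $\cF_\nu(X)$ and
\begin{enumerate}
\item[(B1)] $\cL/4\leq N\leq\cL$, $|\fs|\leq\cL^{2/3}$, and at most $\cL^{2/3}$ indices are low;
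\item[(B2)] $|X_j|\geq Q_j\exp(-\cL^2)$ for all $j$;
\item[(B3)] every class $b\notin\langle\eps\rangle$ with $\supp b\subset\fs$ is non-trivial at the primes of more than $\log\cL$ of the cells $X_j$.
\end{enumerate}

\begin{lemma}\label{lem:boxes}
The good boxes are disjoint, and they contain all but $o(|\cF_\nu(X)|)$ members of $\cF_\nu(X)$.
\end{lemma}

\begin{proof}
Disjointness is clear. We show that each kind of exception occurs $o(X/\sqrt{\log X})$ times. For $0\leq g(p)\leq2$ we have the standard bound \cite[Thm.~III.3.5]{Ten15}
\begin{equation}\label{eq:HT}
\sum_{\substack{\Norm\fn\leq x\\ \fn\text{ squarefree}}}\prod_{p\mid\fn}g(p)\ll\frac{x}{\log x}\exp\Big(\sum_{\Norm p\leq x}\frac{g(p)}{\Norm p}\Big).
\end{equation}
We always take $g=0$ outside $\cP$. The choices $g=2$ and $g=2/3$ show that $\cL/3\leq|\supp d|\leq\cL$ with $O(X(\log X)^{-0.53})$ exceptions. Taking $g(p)=2$ for $\Norm p\leq\exp\exp(\cL^{3/5})$ and $g(p)=1$ otherwise completes the treatment of (B1).

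Counting ideals shows that $O(X\cL/\log X)$ members have two large primes in one interval. The same bound holds for the members of boxes with $N\leq\cL$ which meet $\cF_\nu(X)$ without being contained in it, since their discriminants have norm $X(1+O(\cL/\log X))$.

There are $O((\log X)^2)$ relevant intervals, each with $O(2^{|\fs|})$ cells. Moreover $\sum_\fs2^{|\fs|}/\Norm\fs\ll(\log y)^2$, where $\Norm\fs=\prod_{p\in\fs}\Norm p$. So (B2) fails for at most $X(\log X)^{O(1)}\exp(-\cL^2)$ members.

For (B3), fix $\fs$ with $|\fs|\leq\cL^{2/3}$, and fix $b$. The three quadratic characters of $k(\sqrt{-1},\sqrt b)$ have conductors of norm $\exp((\log X)^{o(1)})$. The value of a Hecke $L$-function at $1+1/\log X$ is bounded by a fixed power of the logarithm of its conductor, so for these characters it is at most $(\log X)^{o(1)}$. Hence $\sum1/\Norm p\leq(1/4+o(1))\cL$, the sum being over the primes of norm at most $X$ which split completely in this field. Take $g=1$ on these primes and $g=1/2$ on the rest of $\cP$. By \eqref{eq:HT}, the pair $(\fs,b)$ causes
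$$\ll2^{\log\cL}\frac{X}{\Norm\fs}(\log X)^{-5/8+o(1)}$$
exceptions. Summing over $b$ and $\fs$ finishes the proof.
\end{proof}

From now on we fix a good box. All estimates are uniform in the box.

\subsection{Bilinear sums}
The next lemma follows an argument of Heilbronn \cite{Hei58}.

\begin{lemma}\label{lem:bilinear}
Let $i<j$, and let $k'/k$ have degree at most $4$. For $p$ in a subset of $X_i$, let $\omega_p$ be distinct Hecke characters of $k'$ of finite order. Suppose that $\disc k'$ and the norms of their conductors are at most $Q_j^{O(1)}$. For $q$ in a subset of $X_j$, let $\fq$ be a prime of $k'$ of relative degree one above $q$. Then, for all complex numbers with $|a_p|,|b_q|\leq1$,
$$\sum_{p,q}a_pb_q\,\omega_p(\fq)\ll|X_i||X_j|\exp(-\cL^3).$$
\end{lemma}

\begin{proof}
Put $Q=Q_j$ and $x=Q^h$, where $h$ is a large fixed integer. By H\"older's inequality, the $h$-th power of the absolute value of the sum is at most
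$$|X_i|^{h-1}\sum_p\Big|\sum_qb_q\omega_p(\fq)\Big|^h\leq h!\,|X_i|^{h-1}\sum_{\Norm\fn\leq x}\Big|\sum_pc_p\omega_p(\fn)\Big|$$
for some $|c_p|=1$. Apply Cauchy--Schwarz in $\fn$, insert the majorant $\exp(1-\Norm\fn/x)$, and expand the square. A diagonal term is $\ll x(\log x)^{O(1)}$. By the convexity bound for Hecke $L$-functions, an off-diagonal term is $\ll x^{1/2}Q^{O(1)}$, which is at most $x/Q$ for large $h$. The original sum is therefore
$$\ll|X_i|\,Q(\log Q)^{O(1)}\big(|X_i|^{-1}+Q^{-1}\big)^{1/(2h)}.$$
Now use (B2) and $Q_i\geq y$.
\end{proof}

For $x$ in the box and $i<j$, put $\xi_{ij}=\xi_{ji}=\pi_{x_i}(\Frob_{x_j})\in\F_2$. A \emph{fibre} is the set of members of the box with a given $\xi$. Lemma \ref{lem:bilinear} with $k'=k$ shows that each fibre has relative density
\begin{equation}\label{eq:fibres}
2^{-\binom N2}+O(\exp(-\cL^3)).
\end{equation}
Up to an error $o(1)$ in all probabilities, we may therefore treat $\xi$ as uniformly random.

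We identify $D$, $H$, $Z$ across the box, as we did on cubes. The space $A$ and the vector $t$ are constant, as are the rows of $\bR$ indexed by $S\cup\fs$. For the other rows we have
\begin{equation}\label{eq:laplace}
(\bR b)_j=\sum_{i\neq j}\xi_{ij}(b_i+b_j)+(\text{a linear form in $b$ depending only on the box}).
\end{equation}
In particular $\bR$ is constant on each fibre. We shall use (B3) in the following form.
\begin{equation}\label{eq:B3}
\begin{gathered}
\text{If $b\in H\smallsetminus\langle d,\eps\rangle$ and $b_1=\dots=b_N$,}\\
\text{then $(\bR b)_j=1$ for more than $\log\cL$ indices $j$.}
\end{gathered}
\end{equation}
To see this, add $d$ to $b$ if necessary, so that $\supp b\subset\fs$.

\subsection{Selmer ranks}
Put $r'=r+1$ if $\nu$ is special, and $r'=r$ otherwise.

\begin{proposition}\label{prop:rank}
For each fixed $s\geq0$, the proportion of the box on which $\dim\Sel^*=s+1+r'-r$ is $P_{r'}(s)+o(1)$.
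\end{proposition}

\begin{proof}
Let $A'$ be the space of $a\in A$ with $(\bR a)_p=0$ for all $p\in\fs$. It is the intersection of $H$ with
$$L=\bigoplus_{v\in D\cap(S\cup\fs)}\langle\varpi_v\rangle\oplus\bigoplus_{j\leq N}V_{x_j}.$$
By \eqref{eq:B3} we have $H\cap L^\perp=\langle\eps\rangle$. As $H=H^\perp$, it follows that $\dim A'=1+\dim L-\dim H=N-r+1$. So $\bar A=A'/(A'\cap\langle d,\eps\rangle)$ has dimension $N-r'$.

Let $Y=\F_2^N/\langle(1,\dots,1)\rangle$. Define $\pi:\bar A\to Y$ by $a\mapsto(a_j)_j$, and $\rho:\bar A\to Y^*$ by $a\mapsto((\bR a)_j)_j$. By Lemma \ref{lem:selmer}(1), the map $\rho$ is well defined and $\rho(a)(\pi a')$ is symmetric in $a$ and $a'$. We must find the distribution of $\dim\ker\rho$.

By \eqref{eq:laplace}, $\rho$ is the sum of a fixed map and the composite of $\pi$ with a uniformly random symmetric map $Y\to Y^*$. On $\ker\pi$, whose dimension is $O(\cL^{2/3})$, it is independent of $\xi$, and it is injective by \eqref{eq:B3}. Let $Y'\subset Y$ be the annihilator of $\rho(\ker\pi)$. By symmetry it contains $\pi(\bar A)$, with codimension $r'-1$. Then $\ker\rho$ is isomorphic to the left kernel of the induced pairing $\pi(\bar A)\times Y'\to\F_2$. This pairing is uniformly distributed among those which are symmetric on $\pi(\bar A)$.

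Thus $\ker\rho$ is cut out by $r'-1$ independent random linear forms on the kernel of a random symmetric matrix whose size tends to infinity. The corank of such a matrix has limiting distribution $P_1$ \cite{Mac69}. Imposing one more random linear form turns $P_n$ into $P_{n+1}$, because
$$2^{-s}P_n(s)+(1-2^{-s-1})P_n(s+1)=P_{n+1}(s).\qedhere$$
\end{proof}

Call a fibre \emph{generic} if the following holds for every $b\in H\smallsetminus\langle d,\eps\rangle$ such that $(\bR b)_j=1$ for at most $\log\cL$ indices $j$:
\begin{equation}\label{eq:balanced}
\Big|\sum_{j\leq n}(-1)^{b_j}\Big|\leq N^{0.9}\quad\text{for all }n\leq N .
\end{equation}

\begin{lemma}\label{lem:generic}\hfill
\begin{enumerate}
\item The generic fibres make up a proportion $1-o(1)$ of the box.
\item On a generic fibre, let $Y\subset H$ be a subspace of bounded dimension which contains $d$ and $\eps$. Suppose that $\bR b$ has a bounded number of non-zero entries for all $b\in Y$. Let $\varphi$ be a linear form on $Y$ with $\varphi(d)=1$ and $\varphi(\eps)=0$. Then each half of $\{1,\dots,N\}$ contains $\gg N$ indices $j$ which are not low and satisfy $b_j=\varphi(b)$ for all $b\in Y$.
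\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:B3}, in (1) we need only consider those $b$ for which the $b_j$ are not all equal. By Hoeffding's inequality, \eqref{eq:balanced} fails for $\ll N2^{N+|\fs|}\exp(-N^{0.8}/2)$ of them. For each of these, \eqref{eq:laplace} shows that $((\bR b)_j)_j$ is uniformly distributed on an affine hyperplane, since a complete bipartite graph is connected. It has at most $\log\cL$ non-zero entries with probability at most $2^{1-N}(N+1)^{\log\cL}$. A union bound and (B1) give (1). Part (2) follows from \eqref{eq:balanced} by Fourier inversion on $Y/\langle d,\eps\rangle$.
\end{proof}

\subsection{Cubes with prescribed symbols}
Let $\cC$ be a fibre and $J\subset\{1,\dots,N\}$. Take $x\in\cC$, and primes $x_j'\in X_j\smallsetminus\{x_j\}$ for $j\in J$. These form a cube if and only if, for all $i<j$, the quadratic symbols between the chosen primes of $X_i$ and of $X_j$ all equal $\xi_{ij}$. All the vertices then lie in $\cC$.

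\begin{proposition}\label{prop:cover}
Let $J$ be a set of bounded size containing no low index. Prescribe arbitrary values for the symbols $[\alpha_i,\alpha_j,\alpha_l]$, $[\eps,\alpha_i,\alpha_j]$ and $\kappa_{ij}$ with $i<j<l$, and also for the $\tau_j$ if $\nu$ is special. Let $h:\cC\to\mathbb{C}$ satisfy $|h|\leq1$. Then the mean of $h$ over $\cC$ differs by $o(1)$ from the mean, over all cubes with the prescribed symbols, of $2^{-|J|}\sum_zh(d_z)$.
\end{proposition}

\begin{proof}
The set of these cubes is stable under interchanging $x_j$ and $x_j'$, so we may replace the mean over the vertices by $h(x)$. Consider the average over all $(x,x')$ of the product of three factors: $h(x)1_\cC(x)$; the indicator function of the $O(N)$ conditions on quadratic symbols which involve some $x_j'$; and the indicator function of the prescribed values. Terms with $x_j'=x_j$ are negligible. We expand the last two factors in characters, and claim that everything except the trivial term contributes $O(\exp(-\cL^3))$. Since $\cC$ has density $\exp(-O(\cL^2))$ by \eqref{eq:fibres}, the proposition follows on comparing with the case $h=1$.

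First take a character of the prescribed symbols which involves a symbol with at least two indices. Let $j$ be the largest index occurring in such a symbol, and let $i$ be the largest index which occurs in a symbol together with $j$. Fix all primes other than $p=x_i'$ and $q=x_j'$. The symbols which involve both $p$ and $q$ add up to
$$[w,\alpha_i,\alpha_j]+e\kappa_{ij},\qquad(w,e)\neq(0,0),$$
where $e\in\{0,1\}$ and $w$ lies in the span of $\eps$ and the $\alpha_l$ with $l<i$.

Put $k'=k(\sqrt{-1},\sqrt w)$. The quadratic conditions which do not involve $q$ ensure that $\phi_{w,\alpha_i}$ defines a quadratic character over $k'$. Those which do not involve $p$ ensure that $q$ splits completely in $k'$; let $\fq$ be the prime above $q$ with Frobenius $y_q$. Let $\omega_p$ be the product of $(-1)^{\phi_{w,\alpha_i}}$ and the $e$-th power of the quartic Kummer character of $\pi_{x_i}\pi_p$. Up to factors of absolute value at most $1$ which depend on only one of $p$ and $q$, the summand is
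$$\omega_p(\fq)\cdot\tfrac12\big(1\pm(-1)^{\pi_p(\Frob_q)}\big).$$

Both $\omega_p$ and its twist by the quadratic character of $\pi_p$ are ramified at some prime above $p$. This is clear if $e=1$. If $e=0$ then $w\neq0$, and \eqref{eq:conj} shows that $\omega_p$ is ramified at exactly half of the primes above $p$. These characters are unramified above $X_i\smallsetminus\{x_i,p\}$, so in each of the two families they are distinct. Their conductors and $\disc k'$ are at most $Q_j^{O(1)}$, and Lemma \ref{lem:bilinear} applies.

For the remaining characters of the symbols, we expand the quadratic conditions as well. A non-trivial term contains the quadratic symbol between some $x_j'$ and a prime of another cell. No other factor depends on both of these primes, so Lemma \ref{lem:bilinear} applies again.

This leaves the non-trivial characters of the $\tau_j$ alone, with $\nu$ special. Then $(\eps,\eps)_v=0$ for all $v$, so $\eps\cup\eps$ vanishes in $\HH^2(G_S,\F_2)$. Hence $\eps$ lifts to a character $\Theta:G_S\to\Z/4\Z$. Apply Artin reciprocity to $\pi_{x_j}\pi_{x_j'}$, which is a square at the places of $S$. With Lemma \ref{lem:redei}(3), this gives
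$$2\tau_j=\Theta(\Frob_{x_j})+\Theta(\Frob_{x_j'}).$$
So we need cancellation in $\sum_{q\in X_j}\sqrt{-1}^{\,\Theta(\Frob_q)}$. After detecting the cell by quadratic characters, we obtain sums of Hecke characters of order $4$ over the primes in an interval. Their conductors have norm $O(y^{\cL})$, and they have no exceptional zero since they are not real. As $j$ is not low, the prime number theorem \cite[Thms.~5.13 and 5.35]{IK04} bounds these sums by $O(Q_j\exp(-c\sqrt{\log Q_j}))$ for some $c>0$. This suffices by (B2).
\end{proof}

\section{Equidistribution of kernels}

The aim of this section is the following result on the space $U$ of Proposition \ref{prop:kernel}.

\begin{theorem}\label{thm:equi}
Fix $s\geq0$, and let $\cC$ be a generic fibre of a good box with $\dim\Sel^*=s+1$. As $d$ runs over $\cC$, the space $U/\langle d+\eps\rangle$ is equidistributed among the $r$-dimensional subspaces of the $(r+s)$-dimensional space $\Sel/\langle d+\eps\rangle$. The error is $o(1)$ as $X\to\infty$, uniformly in $\cC$.
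\end{theorem}

We may assume that $s\geq1$. Put $B_0=\{b\in\Sel:b_1=0\}$ and $A_0=A\cap B_0$. These have dimensions $r+s$ and $s$. Write $B_0=B_1\oplus\langle\eps\rangle$, with $B_1\supset A_0$ if $\nu$ is not special, and put $A_1=A\cap B_1$. By a \emph{form} we mean a linear form on $\Sel$ which vanishes on $d$ and $\eps$. Every $\bar\Lambda\in A_0\otimes B_0$ can be written uniquely as
\begin{equation}\label{eq:Lambda}
\bar\Lambda=\Lambda_1+a_0\otimes\eps+\eps\otimes b_0+c\,\eps\otimes\eps,
\end{equation}
with $\Lambda_1\in A_1\otimes B_1$, $a_0\in A_1$, $b_0\in B_1$ and $c\in\F_2$. Here $b_0=0$ and $c=0$ unless $\nu$ is special.

We fix large integers $m_0$ and $M$, on which implied constants may depend.

\subsection{Configurations}\label{sec:config}
For each $2\leq m\leq m_0$ and each $\bar\Lambda\neq0$ we choose a \emph{configuration}. This consists of a set $J$ of indices which are not low, and of prescribed values for the symbols on $J$. The set $J$ is a disjoint union of $M$ \emph{copies}, each of which is a list of $n$ indices. The indices which occupy the same position in their copies form a \emph{block}, so there are $n$ blocks. Different configurations use disjoint sets of indices. Any symbol not mentioned below is prescribed to be zero.

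For an ordered triple $L=(h,h',h'')$ of indices put
$$\iota_L(b)=b_h+b_{h''},\qquad o_L(b)=b_{h'}+b_{h''}.$$
If its R\'edei symbol is $1$, then Proposition \ref{prop:cube}(1) reads
\begin{equation}\label{eq:triple}
\begin{aligned}
E_Lb&=\iota_L(b)(e_{h'}+e_{h''})+o_L(b)(e_h+e_{h''}),\\
E_L(a,b)&=\iota_L(a)o_L(b)+o_L(a)\iota_L(b).
\end{aligned}
\end{equation}

\subsubsection*{The case $m\geq3$}
For a form $\varphi$, put $a=(1\otimes\varphi)\bar\Lambda\in A_0$ and $b=(\varphi\otimes1)\bar\Lambda\in B_0$. At least one of the following cases occurs. We fix one, together with $\varphi$ in the first four.
\begin{enumerate}
\item[(I)] $a+b\notin\langle\eps\rangle$ for some $\varphi$.
\item[(II)] $a+b=\eps$ for some $\varphi$.
\item[(III)] $a=b\notin\langle\eps\rangle$ for some $\varphi$.
\item[(IV)] $\Lambda_1=0$ and $a_0=b_0\neq0$. We take $\varphi(a_0)=1$, so that $a=b=\eps$.
\item[(V)] $\bar\Lambda=\eps\otimes\eps$. Here we put $a=b=\eps$.
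\end{enumerate}
Indeed, if (I)--(III) fail, then $a=b\in\langle\eps\rangle$ for all $\varphi$, which forces $\Lambda_1=0$ and $a_0=b_0$. The last two cases arise only for special $\nu$.

Each copy consists of \emph{links} $L_1,\dots,L_{m-2}$ and a \emph{terminal}; we say that $L_l$ has level $l$. A link is a triple $(h,h',h'')$, except that in case (V) the link of level $1$ is a pair $(h',h'')$. The terminal is a triple in case (I), a pair $(i,j)$ in cases (II) and (III), and a single index $j$ in cases (IV) and (V). In the five cases we thus have
\begin{equation}\label{eq:n}
n=3m-3,\quad3m-4,\quad3m-4,\quad3m-5,\quad3m-6 .
\end{equation}
Each link $L$ comes with a class $g_L\in A$ such that $\bR g_L=e_{h'}+e_{h''}$. We require the following, where $g$ denotes the class of the last link in the copy under consideration.
\begin{itemize}
\item For every link $L$, the form $o_L$ vanishes on $\Sel$ and on all $g_{L'}$ with $L'\neq L$.
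\item Let $L$ be a link of size three. On $\Sel$, the form $\iota_L$ is $\varphi$ if $L$ has level $1$, and zero otherwise. Moreover $\iota_L(g_{L'})=1$ if and only if $L'$ immediately precedes $L$ in the same copy.
\item In case (I), the form $\iota$ of the terminal vanishes on $\Sel$, and $\iota(g_{L})=1$ if and only if $g_{L}=g$. Its form $o$ vanishes on all $g_L$, and $o(a+b)=1$.
\item In the other cases, $(g_L)_j=1$ if and only if $g_L=g$. In cases (II) and (III) we also require that $(g_L)_i=0$ for all $L$ and that $a_j=0$, with $a_i=0$ in case (II) and $a_i=1$ in case (III).
\end{itemize}

Such indices exist. First choose the pairs $(h',h'')$ one after another by Lemma \ref{lem:generic}(2), in such a way that $o_L$ vanishes on $\Sel$ and on the classes already constructed. Lemma \ref{lem:selmer}(3) provides $g_L$, and Lemma \ref{lem:selmer}(1) gives $o_{L'}(g_L)=o_L(g_{L'})$. So the first condition holds. The $g_L$ are linearly independent modulo $\Sel$, as the vectors $\bR g_L$ have disjoint supports. The remaining indices are supplied by Lemma \ref{lem:generic}(2), applied to the span of $\Sel$ and the $g_L$.

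We prescribe the value $1$ for the R\'edei symbol of each link or terminal of size three, for the symbol $[\eps,\,\cdot\,,\,\cdot\,]$ of each one of size two, and for the symbol $\tau$ of each terminal of size one.

\subsubsection*{The case $m=2$}
Here we arrange that, for every $I\subset J$ which meets all blocks,
\begin{equation}\label{eq:m2}
\bar\Lambda(E_I)=1\quad\text{if and only if $I$ is one of the copies.}
\end{equation}
In this formula $E_I$ is viewed as a bilinear form on $A_0\times B_0$. The indices again come from Lemma \ref{lem:generic}(2).

Suppose first that $\Lambda_1$ is not symmetric in $B_1\otimes B_1$. Choose forms $\iota$ and $o$ with $(\iota\otimes o+o\otimes\iota)\Lambda_1=1$. Each copy is a triple which induces these forms on $\Sel$ and has R\'edei symbol $1$. Then \eqref{eq:triple} gives \eqref{eq:m2}.

Suppose next that $\Lambda_1$ is symmetric and $(\Lambda_1,a_0+b_0)\neq0$. We can write $\Lambda_1$ as the sum of one tensor $a_*\otimes a_*$ and of tensors $a'\otimes a''+a''\otimes a'$, with all entries in $A_1$. Each copy is a pair $(i,j)$ with $i\leq N/2<j$, whose two coordinates agree on $B_1$ with fixed forms $\varphi'$ and $\varphi$. We use Proposition \ref{prop:cube}(2)--(4). If $a_*\neq0$, take $\varphi'=0$ and $\varphi(a_*)=1$. Then $\bar\Lambda(E_{ij})=\kappa_{ij}$, and we prescribe $\kappa_{ij}=1$ for the copies. If $a_*=0$, then
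$$\bar\Lambda(E_{ij})=[\eps,\alpha_i,\alpha_j]\big((\varphi\otimes\varphi')\Lambda_1+(\varphi+\varphi')(a_0+b_0)\big).$$
We choose $\varphi$ and $\varphi'$ so that the second factor is $1$, and prescribe $[\eps,\alpha_i,\alpha_j]=1$ for the copies.

In the remaining case $\Lambda_1=0$, $a_0=b_0$ and $(a_0,c)\neq0$, so $\nu$ is special. Each copy is a single index $j$ with $(a_0)_j+c=1$, and we prescribe $\tau_j=1$. Proposition \ref{prop:cube}(2) and (5) give \eqref{eq:m2}.

\subsection{Schur complements}
Choose a complement $W$ to $\Sel$ in $H$ which contains the classes $g_L$ of all the configurations. Choose a complement $W'$ to $\lambda(\Sel^*)$ in $\F_2^D$ which contains all the $\lambda_{g_L}$. Lift $B_0$ and $W$ to submodules with $Z=\Z_2t\oplus\tilde B\oplus\tilde W$, and lift $\lambda(A_0)$ and $W'$ to direct summands $\tilde A$ and $\tilde W'$ of $\Z_2^D$. We do this in such a way that $\tilde B$ contains a lift $\tilde\eps$ of $\eps$ which vanishes on all the $\sigma_p$. If $\nu$ is special, we also make $\tilde A$ contain a lift $\tilde\lambda_\eps$ of $\lambda_\eps$ which is supported on $S$.

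For $d\in\cC$, the pairing given by $R$ on $(\tilde A\oplus\tilde W')\times(\tilde B\oplus\tilde W)$ has four blocks $R^{11},R^{12},R^{21},R^{22}$. By Lemma \ref{lem:selmer}(2), the last is invertible and the others are divisible by $2$. Put
$$\Xi(d)=R^{11}-R^{12}(R^{22})^{-1}R^{21}.$$
This is an $s\times(r+s)$ matrix with entries in $2\Z_2$.

\begin{lemma}\label{lem:schur}
If $\Xi(d)$ has rank $s$, then $U$ is the direct sum of $\langle d+\eps\rangle$ and the reduction of $\ker\Xi(d)$.
\end{lemma}

\begin{proof}
The right kernel of the block matrix consists of the vectors $f-(R^{22})^{-1}R^{21}f$ with $f\in\ker\Xi(d)$. So it has rank $r$ and the same reduction as $\ker\Xi(d)$. It contains $\ker R\cap(\tilde B\oplus\tilde W)$, which is saturated and has rank $r$ by Proposition \ref{prop:kernel}. The two modules are therefore equal.
\end{proof}

\begin{proposition}\label{prop:top}
Let $2\leq m\leq m_0$, and let $\Lambda\in\tilde A\otimes\tilde B$ have reduction $\bar\Lambda\neq0$. Take a cube in $\cC$ with the index set and the symbols of the configuration for $(m,\bar\Lambda)$. Then
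$$\Lambda(\Xi(d_z))\equiv2^{m-1}\sum_{\text{copies }C}z^C+\sum_{l=1}^n\Phi_l(z)\bmod2^m,$$
where $\Phi_l$ does not depend on the variables in the $l$-th block.
\end{proposition}

\begin{proof}
Let $\Gamma:\Z_2^D\to\tilde W$ be given by the inverse of $R^{22}(0)$, and let $R_\emptyset$ be the block matrix $R(0)$ with $R^{22}(0)$ replaced by zero. Then $R_\emptyset$ is divisible by $2$, and a geometric series gives
\begin{equation}\label{eq:series}
\Xi(d_z)=\sum_{q\geq1}(-1)^{q-1}\sum_{I_1,\dots,I_q\subset J}\big(R_{I_1}\Gamma R_{I_2}\cdots\Gamma R_{I_q}\big)^{11}z^{I_1\cup\dots\cup I_q}.
\end{equation}
We must find the coefficients, modulo $2^m$, of the monomials which meet all $n$ blocks. For $m=2$ only $q=1$ matters, and the claim is \eqref{eq:m2}. So let $m\geq3$.

Write $\Lambda=\Lambda^0+2\Lambda'$, where $\Lambda^0$ is a sum of pure tensors. In case (IV) we take each pure tensor to have at least one factor equal to $\tilde\lambda_\eps$ or $\tilde\eps$. In case (V) we take $\Lambda^0=\tilde\lambda_\eps\otimes\tilde\eps$. For a pure tensor in $\Lambda^0$, let $e$ be the number of such factors in these two cases, and let $e=0$ in the other cases.

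\emph{Step 1: the terms which can contribute.} If $R_{I_l}$ has $2$-adic valuation $n_l\geq1$, then $|I_l|\leq n_l+2$ by Lemma \ref{lem:divisible}. When $n_l=1$, equality requires $I_l$ to be a link or terminal of size three, by Proposition \ref{prop:cube}(1).

A term coming from $2\Lambda'$ vanishes unless $\sum n_l\leq m-2$, and then $\sum|I_l|\leq3m-6\leq n$. Equality throughout would force case (V), with all the $I_l$ being links. The monomial would then miss the terminal block. So these terms do not contribute.

Now take a term coming from $\Lambda^0$. In cases (IV) and (V), if an end factor is adjacent to $\tilde\eps$ or $\tilde\lambda_\eps$, we let $n_l$ be the valuation of its product with the adjacent vector or vectors of this kind. By Lemma \ref{lem:divisible}, each of them lowers the bound for $|I_l|$ by one. Such a factor with $n_l=1$ and $|I_l|=2$ must be a link of size two, by Proposition \ref{prop:cube}(2). The term vanishes unless $\sum n_l\leq m-1$, and then
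$$\sum_l|I_l|\leq m-1+2q-e .$$
By \eqref{eq:n}, this is less than $n$ if $q\leq m-2$. Hence $q=m-1$ and all $n_l$ equal $1$.

In case (I) the bound equals $n$. So the $I_l$ are disjoint links and terminals, and together they contain one index from each block. In the other cases the bound is at most $n+1$, and a factor which contains a terminal index cannot attain its own bound. So there is exactly one such factor, all the other factors are links, and again the $I_l$ are disjoint and contain one index from each block. In every case, the $I_l$ are therefore one link of each level, and one set $I$ which has an index from each terminal block.

\emph{Step 2: the coefficient.} Fix these links and $I$, and write $E=E_I$. The coefficient of their monomial is $2^{m-1}$ times the sum, over all orderings of the factors, of $\bar\Lambda(E_{I_1}\Gamma\cdots\Gamma E_{I_{m-1}})$.

By the choice of $W$ and $W'$, and by Lemma \ref{lem:selmer}(1), every link $L$ satisfies
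$$\Gamma(e_{h'}+e_{h''})\equiv g_L,\qquad o_L\circ\Gamma=\lambda_{g_L}\bR\,\Gamma\equiv\lambda_{g_L}\pmod2 .$$
By \eqref{eq:triple}, if $L$ has size three and $o_L(f)=0$, then $\Gamma E_Lf=\iota_L(f)g_L$. If also $f\in A$, then $\lambda_fE_L\Gamma=\iota_L(f)\lambda_{g_L}$.

Consider cases (I)--(IV). Start with $b'\in\Sel$ and apply $\Gamma E_L$ for a non-empty sequence of distinct links $L$. By the conditions in \S\ref{sec:config}, the result is $\varphi(b')g_{L_l}$ if the sequence is $L_1,\dots,L_l$ from a single copy, and is zero otherwise. The same holds on the left, starting from $\lambda_{a'}$ with $a'\in\Sel^*$. There is only one link of level $1$ among the factors. So a non-zero product has all its links in one copy and on one side of $E$. The sum over the orderings is then
\begin{equation}\label{eq:coefficient}
E(g,b)+E(a,g),
\end{equation}
where $g$ is the class of the last link of this copy.

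In case (V), a link of size three kills $\eps$ and $\lambda_\eps$. So the two end factors are $E$ and $E_{L_1}$. Proposition \ref{prop:cube}(2) gives $\Gamma E_{L_1}\eps=g_{L_1}$ and $\lambda_\eps E_{L_1}\Gamma=\lambda_{g_{L_1}}$, and the same argument leads to \eqref{eq:coefficient}.

It remains to evaluate \eqref{eq:coefficient}. Note that $\bR g$ vanishes at all terminal indices. In case (I) we get $\iota_I(g)\,o_I(a+b)$ from \eqref{eq:triple}. In cases (II) and (III) we get $[\eps,\alpha_i,\alpha_j]\,g_j$ from Proposition \ref{prop:cube}(2) and (3). In cases (IV) and (V) we get $\tau_jg_j$ from Proposition \ref{prop:cube}(5). In each case the value is $1$ exactly when $I$ is the terminal of the copy to which $g$ belongs.
\end{proof}

\subsection{Proof of Theorem \ref{thm:equi}}
Let $m$ and $\Lambda$ be as in Proposition \ref{prop:top}, and put
$$h(d)=\exp\big(2\pi\sqrt{-1}\,\Lambda(\Xi(d))/2^m\big).$$
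We bound the mean of $h$ on a cube as in \cite{BNS92}. One application of Cauchy--Schwarz for each block removes the functions $\Phi_l$, and gives
$$\Big|2^{-|J|}\sum_zh(d_z)\Big|^{2^n}\leq4^{-|J|}\sum_{z,z'}(-1)^{\sum_C\prod_{j\in C}(z_j+z_j')}=(1-2^{1-n})^M .$$
By Proposition \ref{prop:cover}, the mean of $h$ over $\cC$ has absolute value at most $(1-2^{1-n})^{M/2^n}+o(1)$, where $n\leq3m_0$.

Every non-trivial additive character of $\Xi/2\bmod2^{m_0-1}$ is of this form. So if first $M$ and then $X$ are large, the distribution of this matrix on $\cC$ is as close to uniform as we wish.

A Haar-random $s\times(r+s)$ matrix over $\Z_2$ has rank $s$ almost surely. By invariance under $\mathrm{GL}_{r+s}(\Z_2)$, the reduction of its kernel is a uniformly random $r$-dimensional subspace. Outside a set whose measure tends to zero as $m_0\to\infty$, both the rank and this subspace are determined by the matrix modulo $2^{m_0-1}$. The theorem now follows from Lemma \ref{lem:schur} on letting $m_0\to\infty$, since $U$ does not depend on any of the auxiliary choices. \qed

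\section{Distribution of units of norm $-1$}

We now combine the results above. The set $S$ may be enlarged at will, so the next theorem allows any finite collection of local conditions.

\begin{theorem}\label{thm:local}
Let $\nu\in V_S$ satisfy $(\eps,\nu)_v=0$ for all $v\in S$. Then
$$\lim_{X\to\infty}\frac{|\{K\in\cF_\nu(X):-1\in\Norm_{K/k}\OO_K^\times\}|}{|\cF_\nu(X)|}=
\begin{cases}\delta_r^*,&\text{if $\nu$ is special},\\ \delta_r,&\text{otherwise}.\end{cases}$$
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:boxes} and \ref{lem:generic}, we need only consider generic fibres of good boxes. A given non-zero vector of $\F_2^{r+s}$ lies in a proportion $(2^r-1)/(2^{r+s}-1)$ of the $r$-dimensional subspaces. By Proposition \ref{prop:kernel} and Theorem \ref{thm:equi}, this is the limiting proportion of extensions with a unit of norm $-1$ in a generic fibre with $\dim\Sel^*=s+1$. As $P_{r'}$ is a probability distribution, Proposition \ref{prop:rank} shows that the limit in the theorem is
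$$\sum_{s\geq0}P_{r'}(s)\frac{2^r-1}{2^{r'+s}-1}=\frac{2^r-1}{2^{r'}-1}\,\delta_{r'} .\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The set $\cF(X)$ is the disjoint union of the finitely many sets $\cF_\nu(X)$. By Lemma \ref{lem:count}, their sizes are asymptotically proportional to $\Delta_\nu^{-1}$, which is a product of local weights. The special extensions therefore have density $\prod_{v\in S}w_v$ in $\cF$. At a place $v\nmid2\infty$, every class $d$ with $(\eps,d)_v=0$ is special, so $w_v=1$. The density of the special extensions is thus $w(k)$, and Theorem \ref{thm:main} follows from Theorem \ref{thm:local}. \qed

\begin{thebibliography}{xx}

\bibitem{BNS92}
L. Babai, N. Nisan, M. Szegedy, Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. \emph{J. Comput. System Sci.} \textbf{45} (1992), 204--232.

\bibitem{CKMP}
S. Chan, P. Koymans, D. Milovic, C. Pagano, On the negative Pell equation. arXiv:1908.01752.

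\bibitem{FK10}
\'E. Fouvry, J. Kl\"uners, On the negative Pell equation. \emph{Ann. of Math.} \textbf{172} (2010), 2035--2104.

\bibitem{FLN22}
C. Frei, D. Loughran, R. Newton, Number fields with prescribed norms (with an appendix by Y. Harpaz and O. Wittenberg). \emph{Comment. Math. Helv.} \textbf{97} (2022), 133--181.

\bibitem{Hei58}
H. Heilbronn, On the averages of some arithmetical functions of two variables. \emph{Mathematika} \textbf{5} (1958), 1--7.

\bibitem{IK04}
H. Iwaniec, E. Kowalski, \emph{Analytic number theory}. American Mathematical Society, 2004.

\bibitem{Koc02}
H. Koch, \emph{Galois theory of $p$-extensions}. Springer, 2002.

\bibitem{KP}
P. Koymans, C. Pagano, On Stevenhagen's conjecture. arXiv:2201.13424.

\bibitem{KPS}
P. Koymans, C. Pagano, M. Shusterman, Chowla's non-vanishing conjecture over $\F_q(T)$. arXiv:2609.11855.

\bibitem{Mac69}
J. MacWilliams, Orthogonal matrices over finite fields. \emph{Amer. Math. Monthly} \textbf{76} (1969), 152--164.

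\bibitem{Mor12}
M. Morishita, \emph{Knots and primes}. Springer, 2012.

\bibitem{NSW08}
J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}. Second edition. Springer, 2008.

\bibitem{She26}
J. Shen, Chowla's nonvanishing conjecture over global function fields of odd characteristic. arXiv:2612.34089.

\bibitem{Smi17}
A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture. arXiv:1702.02325.

\bibitem{Smi22}
A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I. arXiv:2207.05674.

\bibitem{Ste93}
P. Stevenhagen, The number of real quadratic fields having units of negative norm. \emph{Experiment. Math.} \textbf{2} (1993), 121--136.

\bibitem{Ste22}
P. Stevenhagen, Redei reciprocity, governing fields, and negative Pell. arXiv:1806.06250.

\bibitem{Ten15}
G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}. Third edition. American Mathematical Society, 2015.

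\end{thebibliography}
\end{document}
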